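\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{intthm}{Main Theorem}

\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{ex}[lem]{Example}
\newtheorem{notn}[lem]{Notation}
\newtheorem{fact}[lem]{Fact}
\newtheorem*{convention}{Convention}

\newcommand{\HH}{\operatorname{H}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\xra}{\xrightarrow}
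\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\numberwithin{equation}{lem}

\begin{document}

\title{Liftings and Non-Rigidity of Normal Surface Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a singular point of a normal surface is never rigid, in any
characteristic, by giving sharp lower bounds for its Tjurina number.
\end{abstract}

\maketitle

\section*{Introduction}

\begin{convention}
The field $k$ is algebraically closed, and $(R,\m)$ is the local ring of a
closed point on a normal surface over $k$.
\end{convention}

A singularity is \emph{rigid} when all of its deformations are trivial.
In dimensions three and higher, rigid singularities are plentiful,
as the following result of Schlessinger~\cite{schlessinger:rqs} shows.

\begin{theorem*}
Let $G\subset\operatorname{GL}_d(\mathbb C)$ be a finite group that acts freely
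away from the origin. If $d\geq 3$, then $\mathbb C^d/G$ is rigid.
\end{theorem*}

Our subject is dimension two. Here the union of two planes meeting in a point
is rigid, but it is not normal. It is a long-standing conjecture that no
\emph{normal} surface singularity is rigid; see~\cite{greuel:dss,gls:isd},
and see~\cite{schlessinger:ors} for the early examples. The conjecture is known
for special classes. These include complete intersections, rational
singularities~\cite{artin:acbr,wahl:ed}, and quasi-homogeneous Gorenstein
singularities~\cite{wahl:qh,yau:l2}. To our knowledge, the general case has
remained open. We prove it in this paper.

Our approach has a loose parallel in the lifting method of Nasseh and
Sather-Wagstaff~\cite{nasseh:lql}, which extends that of Auslander, Ding, and
Solberg~\cite{auslander:lawlom}. They trade a badly behaved quotient for a better
model, the Koszul complex. On that model they lift along one element at a time,
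with a cohomology module recording the failure to lift. When the error
terms are boundaries, they remove them by a convergent sequence of changes of
basis. We work with a resolution of singularities as the model,
and we do not invoke their theorems. Counting the sections that fail to lift
along a two-term Koszul complex leads to parts~\eqref{main-a} and~\eqref{main-b}
below. A convergent change of basis gives part~\eqref{main-c}.

\begin{intthm}
Let $r$, $e$, and $n$ be the Cohen-Macaulay type, the multiplicity, and the
embedding dimension of $R$. Let $\tau$ be the dimension of the space of
first-order deformations of $R$.
\begin{enumerate}[\rm(a)]
\item\label{main-a} One has $\tau\geq 2(r-1)$.
\item\label{main-b} If $R$ is Gorenstein, then $\tau\geq 2e-n\geq e-1$.
\item\label{main-c} If $k$ has characteristic $0$ and $R$ is not Gorenstein, then
$R$ has a non-trivial formal deformation over $k[\![s]\!]$.
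\end{enumerate}
By~\eqref{main-a} and~\eqref{main-b}, the ring $R$ is rigid if and only if it is
regular.
\end{intthm}

The three parts are contained in Theorems~\ref{thm-type}, \ref{thm-gor},
and~\ref{thm-lift}, and the final assertion is Corollary~\ref{cor-rigid}.
That corollary also covers complete local rings and complex analytic germs.
We do not know whether part~\eqref{main-c} extends to singular Gorenstein rings.
We also make no claim about the companion conjectures for reduced curves and
artinian algebras.

Several of our tools have been used on these questions before. The description of
$\tau$ by differential forms in Lemma~\ref{lem-tau} is well known; see, for
instance, Behnke and Kn\"orrer~\cite{behnke:idrss}. Estimates for $\tau$ by way of
forms on a resolution occur in the work of Yau~\cite{yau:l2} and
Wahl~\cite{wahl:qh}, which is the closest to ours. Lemma~\ref{lem-poles} is
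familiar from the theory of full sheaves~\cite{esnault:rm}. Blowing down
deformations of a resolution is also a classical
device~\cite{artin:acbr,wahl:ed}. Our contribution is to compare the first
cohomology of a twisted sheaf of logarithmic $1$-forms with that of its dual.
In dimension two the dual is another twist of the same sheaf, so the two can be
joined by a chain of lifting problems.

Section~\ref{sec-background} collects the results on deformations and resolutions
that we quote. Section~\ref{sec-forms} expresses $\tau$ in terms of forms and
records how cohomology changes under twisting. The Main Theorem is proved in
Section~\ref{sec-main}.

\section{Deformations and Resolutions}\label{sec-background}

We write $\ell(-)$ for length over $R$, which agrees with dimension over $k$.
The ring $R$ is Cohen-Macaulay; we denote its canonical module by $\omega$.
Set $X=\Spec R$ and $U=X\smallsetminus\{\m\}$.

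\begin{defn}
A \emph{deformation} of $R$ over an artinian local $k$-algebra $S$ with residue
field $k$ is a flat $S$-algebra $R'$ with an isomorphism $R'\otimes_Sk\cong R$.
A \emph{formal deformation} over $k[\![s]\!]$ is a compatible system of
deformations over the rings $S_j=k[s]/(s^j)$. The isomorphism classes of
deformations over $S_2$ form an $R$-module $T^1_R$. Its length is the
\emph{Tjurina number} $\tau$.
\end{defn}

\begin{fact}\label{fact-def}
One has $T^1_R\cong\Ext^1_R(\Omega_{R/k},R)$. This module has finite length and
is unchanged by completion. The ring $R$ is rigid if and only if $\tau=0$.
Also, $R$ has a formal miniversal deformation, from which every formal
deformation is induced. See~\cite{hartshorne:dt}.
\end{fact}

\begin{defn}
A \emph{resolution} is a projective birational morphism $\pi\colon Y\to X$ such
that $Y$ is regular, $\pi$ is an isomorphism over $U$, and the reduced closed
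fiber $E$ is a curve. We identify $U$ with $Y\smallsetminus E$.
A \emph{cycle} is a divisor supported on $E$.

We write $\Omega_Y$ for the rank-two bundle of $1$-forms over $k$, and we set
$\Theta_Y=\Omega_Y^\vee$ and $K=\det\Omega_Y$. Thus $\omega=\HH^0(U,K)$.
For a coherent sheaf $\cF$ on $Y$, we set $\HH^i(\cF)=\HH^i(Y,\cF)$ and
$h^i(\cF)=\ell(\HH^i(\cF))$.
\end{defn}

\begin{fact}\label{fact-res}
Resolutions exist in every characteristic~\cite{lipman:dtds}. By blowing up
closed points, one can make $E$ a divisor with simple normal crossings. In the
same way, one can make the pullbacks of finitely many non-zero fractional ideals
invertible, modulo torsion. If $R$ is singular, then it has a unique
\emph{minimal} resolution, on which $K\cdot C\geq 0$ for each component $C$ of~$E$.
\end{fact}

In the next four facts, $Y$ is an arbitrary resolution.

\begin{fact}\label{fact-coh}
One has $\HH^0(\cO_Y)=R$, and every non-empty closed subset of $Y$ meets $E$.
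For a coherent sheaf $\cF$, one has $h^1(\cF)<\infty$ and $\HH^2(\cF)=0$.
A closed subscheme of $Y$ containing no component of $E$ is finite over $X$,
hence affine. Consequently, a map of coherent sheaves that is surjective at
the generic points of $E$ induces a surjection on $\HH^1$.
\end{fact}

\begin{fact}\label{fact-rr}
Let $\cF$ be a vector bundle of rank two on $Y$, and let $Z$ be an effective
cycle. The Riemann-Roch theorem and Serre duality on $Z$ give
$$\chi(\cF|_Z)=\det\cF\cdot Z-K\cdot Z-Z^2
\qquad\text{and}\qquad
h^0(\cF|_Z)=h^1\bigl((\cF^\vee\otimes K(Z))|_Z\bigr).$$
\end{fact}

\begin{fact}\label{fact-dual}
For each vector bundle $\cF$ on $Y$, the local cohomology module $\HH^1_E(\cF)$
is naturally the $k$-dual of $\HH^1(\cF^\vee\otimes K)$. Moreover, $\HH^1(K)=0$.
Both statements hold in every characteristic; see~\cite[\S2]{lipman:dtds}.
\end{fact}

\begin{fact}\label{fact-mult}
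If $\m\cO_Y=\cO_Y(-M)$ for a cycle $M$, then $e=-M^2$; see~\cite{wagreich:ess}.
Since $R$ is Cohen-Macaulay of dimension two, Abhyankar's
inequality~\cite{abhyankar:lrhed} reads $n\leq e+1$.
\end{fact}

Our last fact is needed only for part~\eqref{main-c} of the Main Theorem.

\begin{fact}\label{fact-artin}
Let $X_0$ be a normal affine surface with exactly one singular point, whose local
ring is $R$. By a theorem of Artin~\cite[Theorem 1]{artin:acbr}, the functor that
sends a $k$-scheme $S$ to the set of simultaneous minimal resolutions of
$X_0\times S$ is represented by an algebraic space locally of finite type.
This space has just one $k$-point, so its complete local ring is artinian.
Every $k$-algebra map from that ring to $k[\![s]\!]$ therefore factors through $k$.

We use this in the following form. Let $Y_j\to X\times\Spec S_j$ for $j\geq1$ be a
compatible system of proper morphisms, where $Y_j$ is flat over $S_j$ and $Y_1$ is
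the minimal resolution. These morphisms are isomorphisms over $U$, so they extend
to simultaneous minimal resolutions of $X_0\times\Spec S_j$. Hence $Y_2$ is the
trivial deformation of $Y_1$.
\end{fact}

\section{Differential Forms and Liftings of Sections}\label{sec-forms}

We first translate the Main Theorem into a statement about forms on $U$.
We then set up the counting rules used to produce such forms.

\begin{notn}\label{notn-W}
Set $W=\HH^0(U,\Omega_U\otimes\det\Omega_U)$, and let $W_0$ be the image of the
natural map $\Omega_{R/k}\otimes_R\omega\to W$. Thus $W_0$ is generated by the
elements $df\otimes\eta$ with $f\in\m$ and $\eta\in\omega$.
\end{notn}

\begin{lem}\label{lem-tau}
One has $\tau=\ell(W/W_0)$.
\end{lem}

\begin{proof}
Write $\Omega=\Omega_{R/k}$. As $\mathbf{R}\!\Hom_R(\omega,\omega)\simeq R$,
adjunction yields an exact sequence
$$0\to\Ext^1_R(\Omega\otimes_R\omega,\omega)\to\Ext^1_R(\Omega,R)
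\to\Hom_R(\Tor_1^R(\Omega,\omega),\omega).$$
The Tor module has finite length, so the last term is $0$. By local duality,
$T^1_R$ is therefore dual to $\HH^1_\m(\Omega\otimes_R\omega)$. This module is
the cokernel of $\Omega\otimes_R\omega\to W$.
\end{proof}

In the next three lemmas, $\cF$ is a vector bundle on a resolution $Y$.
The first one produces sections with poles along $E$.

\begin{lem}\label{lem-poles}
One has
$\ell\bigl(\HH^0(U,\cF)/\HH^0(\cF)\bigr)\geq h^1(\cF^\vee\otimes K)-h^1(\cF)$.
\end{lem}

\begin{proof}
Apply Fact~\ref{fact-dual} to the exact sequence
\[0\to\HH^0(\cF)\to\HH^0(U,\cF)\to\HH^1_E(\cF)\to\HH^1(\cF).\qedhere\]
\end{proof}

The second one measures the failure of sections to lift along a Koszul complex.

\begin{lem}\label{lem-koszul}
Let $\sigma$ be a section of a line bundle $\cN$ on $Y$ whose divisor $D$ contains
no component of $E$. Let $\lambda_D(\cF)$ be the length of the cokernel of
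$\HH^0(\cF)\to\HH^0(\cF|_D)$. Then
$$h^1(\cF\otimes\cN^{-1})-h^1(\cF)=\lambda_D(\cF)\geq 0.$$
\end{lem}

\begin{proof}
The Koszul complex on $\sigma$ gives an exact sequence
$$0\to\cF\otimes\cN^{-1}\xra{\sigma}\cF\to\cF|_D\to0.$$
Fact~\ref{fact-coh} implies that $\HH^1(\cF|_D)=0$. Now take lengths in the long
exact sequence.
\end{proof}

The third one treats divisors that lie inside $E$.

\begin{lem}\label{lem-cycle}
For each effective cycle $Z$, one has
$$\ell\bigl(\HH^0(\cF)/\HH^0(\cF(-Z))\bigr)+h^1(\cF(-Z))-h^1(\cF)=\chi(\cF|_Z).$$
\end{lem}

\begin{proof}
Take lengths in the long exact sequence of $0\to\cF(-Z)\to\cF\to\cF|_Z\to0$.
\end{proof}

We next fix the resolution and the bundle to which these lemmas are applied.

\begin{notn}\label{notn-Y}
Using Fact~\ref{fact-res}, choose a resolution $Y$ with three properties:
the divisor $E$ has simple normal crossings; one has $\m\cO_Y=\cO_Y(-M)$ for a cycle
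$M$; and the sheaf $\cL$ of rational $2$-forms generated by $\omega$ is invertible.
Then $M\geq E$ and $\cL|_U=K|_U$. Since $\cL$ is globally generated, it has
non-negative degree on each component of $E$. Set
$$\cE=\Omega_Y(\log E).$$
For each cycle $Z$, we view $\HH^0(\cE(-Z)\otimes\cL)$ as a submodule of $W$.

As $k$ is infinite, there is an element $\sigma\in\omega$ that generates $\cL$ at
the generic points of $E$. Let $B$ be its divisor as a section of $\cL$.
Likewise, choose $t\in\m$ that generates $\cO_Y(-M)$ at the generic points of $E$ and
at the finitely many points of $B\cap E$. Let $A$ be its divisor as a section of
$\cO_Y(-M)$. Neither $A$ nor $B$ contains a component of $E$. The closed set
$A\cap B$ misses $E$, so it is empty. By Fact~\ref{fact-mult}, we have $A\cdot M=e$.
\end{notn}

\begin{lem}\label{lem-log}
Adopt Notations~\ref{notn-W} and~\ref{notn-Y}, and let $Z$ be a cycle.
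\begin{enumerate}[\rm(a)]
\item\label{log-a} One has $W_0\subseteq\HH^0(\cE(-M)\otimes\cL)$.
\item\label{log-b} One has
$(\cE(-Z)\otimes\cL)^\vee\otimes K\cong\cE(Z-E)\otimes\cL^{-1}$.
\item\label{log-c} If $Z\geq E$, then
$\chi\bigl((\cE(Z-E)\otimes\cL)|_{2Z-E}\bigr)=2\,\cL\cdot(2Z-E)$.
\end{enumerate}
\end{lem}

\begin{proof}
\eqref{log-a} Near a point of $E$, choose coordinates $u,v$ such that $M$ is defined
by $u^av^b$. An element $f\in\m$ has the form $u^av^bg$ with $g$ regular, and
$$df=u^av^b\Bigl(dg+ag\,\frac{du}{u}+bg\,\frac{dv}{v}\Bigr).$$
Hence $df$ is a section of $\cE(-M)$. Also, $\omega\subseteq\HH^0(\cL)$ by definition.

\eqref{log-b} The bundle $\cE$ has rank two and determinant $K(E)$. The wedge product
thus gives $\cE^\vee\otimes K\cong\cE(-E)$.

\eqref{log-c} The determinant of $\cE(Z-E)\otimes\cL$ is
$K(2Z-E)\otimes\cL^{2}$. Substitute this into Fact~\ref{fact-rr}.
\end{proof}

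It remains to relate $\cL$ to the type $r$, that is, to the minimal number of
generators of $\omega$.

\begin{lem}\label{lem-type}
With Notation~\ref{notn-Y}, one has $r-1\leq\cL\cdot M$.
\end{lem}

\begin{proof}
Set $N=\HH^0(\cL|_B)$, a finitely generated $R$-module. The divisor of the function
$t$ is $M+A$. It has no component in common with $B$, and $A\cap B=\emptyset$.
Hence $t$ is a non-zero-divisor on $N$, and $\ell(N/tN)=B\cdot M=\cL\cdot M$.

The kernel of $\HH^0(\cL)\to N$ is $\HH^0(\cO_Y)\sigma=R\sigma$, so
$N'=\omega/R\sigma$ is a submodule of $N$. The multiplicity with respect to $t$ is
additive and non-negative, and $t$ is a non-zero-divisor on both modules. Therefore
\[r-1\leq\ell(N'/\m N')\leq\ell(N'/tN')\leq\ell(N/tN)=\cL\cdot M.\qedhere\]
\end{proof}

\section{Non-Rigidity and Liftings of Deformations}\label{sec-main}

Part~\eqref{main-a} of the Main Theorem comes from the following finer estimate.

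\begin{thm}\label{thm-type}
With Notation~\ref{notn-Y}, one has
$$\tau\geq 2\,\cL\cdot(2M-E)\geq 2(r-1).$$
\end{thm}

\begin{proof}
Consider the bundles
$$\cF=\cE(M-E)\otimes\cL
\qquad\text{and}\qquad
\cF'=\cF(-(2M-E))=\cE(-M)\otimes\cL.$$
Lemma~\ref{lem-log}\eqref{log-b} gives
$\cF^\vee\otimes K\cong\cE(-M)\otimes\cL^{-1}=\cF'\otimes\cL^{-2}$.
Applying Lemma~\ref{lem-koszul} twice with the section $\sigma$, we find that
$h^1(\cF^\vee\otimes K)\geq h^1(\cF')$. Hence Lemma~\ref{lem-poles} yields
\begin{equation}\label{eq-a1}
\ell\bigl(W/\HH^0(\cF)\bigr)\geq h^1(\cF')-h^1(\cF).
\end{equation}
On the other hand, Lemmas~\ref{lem-cycle} and~\ref{lem-log}\eqref{log-c} show that
\begin{equation}\label{eq-a2}
\ell\bigl(\HH^0(\cF)/\HH^0(\cF')\bigr)=2\,\cL\cdot(2M-E)-h^1(\cF')+h^1(\cF).
\end{equation}
When we add~\eqref{eq-a1} and~\eqref{eq-a2}, the cohomological terms cancel. As
$W_0\subseteq\HH^0(\cF')$ by Lemma~\ref{lem-log}\eqref{log-a}, we conclude from
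Lemma~\ref{lem-tau} that
$$\tau\geq\ell\bigl(W/\HH^0(\cF')\bigr)\geq2\,\cL\cdot(2M-E).$$
Finally, $\cL\cdot(M-E)\geq0$ because $M\geq E$. The second inequality of the theorem
thus follows from Lemma~\ref{lem-type}.
\end{proof}

When $R$ is Gorenstein, the bundle $\cL$ is trivial and Theorem~\ref{thm-type} gives
no information. In that case we lift along $t$ instead of $\sigma$. This proves
part~\eqref{main-b}.

\begin{thm}\label{thm-gor}
If $R$ is Gorenstein, then $\tau\geq 2e-n\geq e-1$.
\end{thm}

\begin{proof}
Adopt Notations~\ref{notn-W} and~\ref{notn-Y}, and use a generator of $\omega$ to
identify $\cL$ with $\cO_Y$. Then $W_0$ is a quotient of $\Omega_{R/k}$, so it is
generated by $n$ elements. For each cycle $Z$, set
$$W(Z)=\HH^0(\cE(-Z))\qquad\text{and}\qquad h(Z)=h^1(\cE(-Z)).$$
By Lemma~\ref{lem-log}\eqref{log-a}, there are inclusions
$$W_0\subseteq W(M)\subseteq W(E)\subseteq W(0)\subseteq W.$$

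Claim: For $Z=E$ and for $Z=M$, one has
\begin{equation}\label{eq-b1}
h(Z-M)-h(Z)\geq 2e-n-\ell\bigl(W(Z)/W_0\bigr).
\end{equation}
Indeed, $t$ is a section of $\cO_Y(-M)$ with divisor $A$. By Lemma~\ref{lem-koszul},
the left-hand side is the length of the cokernel of the restriction map
$W(Z)\to P$, where $P=\HH^0(\cE(-Z)|_A)$. Since $A$ is affine and
$\m\cO_Y=\cO_Y(-M)$, the quotient $P/\m P$ is the space of sections of a rank-two
bundle on the finite scheme $A\cap M$. Its dimension is $2A\cdot M=2e$.
As $W_0$ has $n$ generators, the cokernel of $W_0\to P$ has length at least $2e-n$.
Enlarging $W_0$ to $W(Z)$ lowers this length by at most $\ell(W(Z)/W_0)$, which
proves the claim.

Next, Lemma~\ref{lem-log}\eqref{log-c} says that $\chi(\cE|_E)=0$. Hence
Lemma~\ref{lem-cycle} gives
\begin{equation}\label{eq-b2}
h(E)-h(0)=-\ell\bigl(W(0)/W(E)\bigr).
\end{equation}
Apply Lemmas~\ref{lem-poles} and~\ref{lem-log}\eqref{log-b} to $\cE(-M)$, and then
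use~\eqref{eq-b1} and~\eqref{eq-b2}:
\begin{align*}
\ell\bigl(W/W(M)\bigr)
&\geq h(E-M)-h(M)\\
&=\bigl[h(E-M)-h(E)\bigr]+\bigl[h(E)-h(0)\bigr]+\bigl[h(0)-h(M)\bigr]\\
&\geq 2(2e-n)-\ell\bigl(W(0)/W_0\bigr)-\ell\bigl(W(M)/W_0\bigr).
\end{align*}
Rearranging and using Lemma~\ref{lem-tau}, we obtain
$$2(2e-n)\leq\ell(W/W_0)+\ell\bigl(W(0)/W_0\bigr)\leq2\tau.$$
The inequality $2e-n\geq e-1$ is from Fact~\ref{fact-mult}.
\end{proof}

Together, these two theorems settle the conjecture from the introduction.

\begin{cor}\label{cor-rigid}
The ring $R$ is rigid if and only if it is regular. The same is true for complete
normal two-dimensional local $k$-algebras with residue field $k$, and for germs of
normal complex analytic surfaces.
\end{cor}

\begin{proof}
If $R$ is regular, then $\Omega_{R/k}$ is free, so $\tau=0$. Conversely, assume that
$\tau=0$. Theorem~\ref{thm-type} forces $r=1$, so $R$ is Gorenstein.
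Theorem~\ref{thm-gor} then gives $e=1$. By Fact~\ref{fact-mult} we have $n\leq2$,
so $R$ is regular.

A normal surface singularity is isolated. In the complete and analytic cases, its
completion is therefore isomorphic to that of a ring $R$ as in our Convention,
by~\cite[Theorem 3.8]{artin:aas}. Both regularity and the Tjurina number can be
read from the completion.
\end{proof}

So far we have produced deformations of first order. To lift one of them to all
orders, we pass to the minimal resolution. The cycle $F$ in the next lemma is the
cohomological cycle of~\cite{reid:cas}.

\begin{lem}\label{lem-F}
Assume that $k$ has characteristic $0$ and that $R$ is not Gorenstein. Let $Y$ be the
minimal resolution, and let $F$ be the smallest cycle such that $F\geq0$ and
$\omega\subseteq\HH^0(K(F))$.
\begin{enumerate}[\rm(a)]
\item\label{F-a} The map $\HH^1(\cO_Y(-F))\to\HH^1(\cO_Y)$ is zero.
\item\label{F-b} The map $\HH^1(\Theta_Y(-F))\to\HH^1(\Theta_Y)$ is not zero.
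\end{enumerate}
\end{lem}

\begin{proof}
\eqref{F-a} By Fact~\ref{fact-dual}, the dual map is $\HH^1_E(K)\to\HH^1_E(K(F))$.
Since $\HH^1(K)=0$, the connecting map $\omega\to\HH^1_E(K)$ is surjective.
Every element of $\omega$ extends to a section of $K(F)$, so it maps to zero in
$\HH^1_E(K(F))$.

\eqref{F-b} Set $\cN=K(F)$, so that $\Theta_Y(-F)\cong\Omega_Y\otimes\cN^{-1}$.
The kernel of the map in question is a quotient of $\HH^0(\Theta_Y|_F)$.
By Fact~\ref{fact-rr}, it is enough to show that
\begin{equation}\label{eq-F1}
h^1(\Omega_Y\otimes\cN^{-1})>h^1\bigl((\Omega_Y\otimes\cN)|_F\bigr).
\end{equation}
By the minimality of $F$, a general element $\eta\in\omega$ generates $\cN$ at the
generic points of $F$. Fact~\ref{fact-coh} then provides surjections
\begin{equation}\label{eq-F2}
\begin{split}
\HH^1(\Omega_Y\otimes\cN^{-1})
&\to\HH^1\bigl((\Omega_Y\otimes\cN^{-1})|_F\bigr)\\
&\xra{\eta}\HH^1(\Omega_Y|_F)
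\xra{\eta}\HH^1\bigl((\Omega_Y\otimes\cN)|_F\bigr).
\end{split}
\end{equation}
We prove~\eqref{eq-F1} by showing that one of these maps has a non-zero kernel.

Case 1: Some component $C$ of $E$ does not occur in $F$.
The map $\HH^1(\cO_Y)\to\HH^1(\cO_F)\oplus\HH^1(\cO_C)$ is surjective by
Fact~\ref{fact-coh}, and its first component is injective by part~\eqref{F-a}.
Hence $\HH^1(\cO_C)=0$, that is, $C\cong\mathbb P^1$. Since $Y$ is minimal, we have
$\cN\cdot C=K\cdot C+F\cdot C\geq0$. It follows that
$\HH^1(\Omega_C\otimes\cN^{-1})\neq0$. By Fact~\ref{fact-coh} again, the map
$$\HH^1(\Omega_Y\otimes\cN^{-1})\to
\HH^1\bigl((\Omega_Y\otimes\cN^{-1})|_F\bigr)\oplus\HH^1(\Omega_C\otimes\cN^{-1})$$
is surjective. Thus the first map in~\eqref{eq-F2} is not injective.

Case 2: Every component of $E$ occurs in $F$.
Let $D$ be the divisor of $\eta$ as a section of $\cN$; it contains no component of
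$E$. If $D$ were empty, then we would have $\omega=R\eta$, and $R$ would be
Gorenstein. So $D$ meets $E$, and $D\cdot C>0$ for some component $C$ of $E$.

Let $g_i$ be local equations for $D$ on an open cover of $Y$, and let
$c\in\HH^1(\Omega_Y)$ be the class of the cocycle $dg_i/g_i-dg_j/g_j$.
On the normalization $\widetilde C$ of $C$, this class becomes $\pm D\cdot C$ in
$\HH^1(\widetilde C,\Omega_{\widetilde C})\cong k$. That element is non-zero, as
$k$ has characteristic $0$. Since $C\leq F$, the image of $c$ in
$\HH^1(\Omega_Y|_F)$ is non-zero. However, each $dg_i/g_i$ is a section of
$\Omega_Y(D)\cong\Omega_Y\otimes\cN$, so $\eta c=0$. Thus the last map
in~\eqref{eq-F2} is not injective.
\end{proof}

We can now prove part~\eqref{main-c} of the Main Theorem. As
in~\cite{nasseh:lql}, the error term in a differential consists of boundaries,
and completeness lets us remove it by a change of basis.

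\begin{thm}\label{thm-lift}
Assume that $k$ has characteristic $0$ and that $R$ is not Gorenstein. Then $R$ has a
non-trivial formal deformation over $k[\![s]\!]$. In particular, the base of its
miniversal deformation has positive dimension.
\end{thm}

\begin{proof}
Let $Y$ and $F$ be as in Lemma~\ref{lem-F}. A very ample line bundle on $Y$ has two
sections with no common zero on $E$. Their non-vanishing loci $V_1$ and $V_2$ are
affine and cover $Y$. Set $V=V_1\cap V_2$, and consider the \v Cech complex
$$C^0=\cO_Y(V_1)\times\cO_Y(V_2)\xra{\ \partial\ }C^1=\cO_Y(V),
\qquad \partial(a_1,a_2)=a_2-a_1.$$
Its kernel is $R$. Let $J\subseteq C^1$ be the ideal of sections of $\cO_Y(-F)$ over
$V$. By Lemma~\ref{lem-F}\eqref{F-a}, there is a $k$-linear map $z\colon J\to C^0$
such that $\partial z$ is the inclusion. By Lemma~\ref{lem-F}\eqref{F-b}, there is a
section $\xi$ of $\Theta_Y(-F)$ over $V$ whose class in $\HH^1(\Theta_Y)$ is
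non-zero. This section is a derivation of $C^1$ with values in $J$.

Extend $\partial$ and $z$ coefficientwise to power series in $s$. Glue
$V_1\times\Spec S_j$ to $V_2\times\Spec S_j$ by the automorphism $\exp(s\xi)$.
This gives a compatible system of deformations $Y_j$ of $Y$, and $Y_2$ is non-trivial
by the choice of $\xi$. The \v Cech differential of $Y_j$ is the reduction modulo
$s^j$ of
$$\partial_s=\partial-\epsilon\colon C^0[\![s]\!]\to C^1[\![s]\!],
\qquad\text{where}\quad
\epsilon(a_1,a_2)=\sum_{i\geq1}\frac{s^i}{i!}\,\xi^i(a_1).$$
The map $\epsilon$ takes values in $sJ[\![s]\!]$, so we have
$$\partial_s=\partial\circ(1-z\epsilon).$$
The series $\sum_{i\geq0}(z\epsilon)^i$ converges $s$-adically to an inverse of
$1-z\epsilon$. Hence $1-z\epsilon$ restricts to a $k[\![s]\!]$-linear bijection from
the ring $R'=\Ker\partial_s$ onto $R[\![s]\!]$, and it is the identity modulo $s$.
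It follows that the rings $R_j=R'/s^jR'=\HH^0(\cO_{Y_j})$ form a formal deformation
of $R$. The natural morphisms $Y_j\to\Spec R_j$ are proper, since they reduce to
$\pi$.

If this formal deformation were trivial, then Fact~\ref{fact-artin} would apply to
these morphisms, and $Y_2$ would be trivial. So the deformation is non-trivial.
It is induced by a map from the base ring of the miniversal deformation to
$k[\![s]\!]$, and this map cannot factor through $k$. The base ring is therefore not
artinian.
\end{proof}

Our final example shows that neither bound in the Main Theorem can be improved, and
that the Gorenstein hypothesis in part~\eqref{main-b} is needed.

\begin{ex}
Let $k=\mathbb C$. For the ordinary double point $xy=z^2$, one has $e=2$ and $n=3$,
and $\tau=1=2e-n$. For the cone over the rational normal curve of degree $d\geq3$,
one has $r=d-1$ and $\tau=2d-4=2(r-1)$; see~\cite{pinkham:dav}.

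Now let $C$ be a smooth projective curve of genus $g\geq2$ that is not hyperelliptic,
embedded by a line bundle of degree $d\gg0$. By Mumford's
theorem~\cite{mumford:rps}, the module $T^1_R$ of the cone over $C$ is concentrated
in degree $0$. Its dimension is at most $4g-3$, the number of moduli of a curve with a
line bundle. Since $e=d$, we have $\tau<e-1$ for large $d$.
\end{ex}

\end{document}
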